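\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amssymb,amsopn}
\usepackage[margin=1in]{geometry}
\title{Rigid cohomology as a localizing invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\TPr}{\mathrm{TP}^{\mathrm{ref}}}
\newcommand{\HQ}{\mathrm H\mathbf Q}
\newcommand{\pf}{\noindent\textbf{Proof: }}

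\begin{document}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We prove that, once $p$ is inverted, the refined topological periodic cyclic homology of Efimov and Scholze computes the rigid cohomology of any variety, smooth or not, over a perfect field of characteristic $p$. This gives an a priori definition of a localizing invariant that extends rigid cohomology, a problem raised by Annala, Hoyois and Iwasa. The main step is a general theorem: after inverting $p$, a localizing invariant that commutes with filtered colimits takes the same value on a scheme of characteristic $p$ and on its perfection. All these invariants therefore satisfy cdh descent, and the localizing motive of any variety becomes dualizable.

\tableofcontents

\section*{Introduction}

Topological periodic cyclic homology $\TP$ is a cohomology theory for stable categories that are linear over a perfect field $k$ of characteristic $p$. It is a \emph{localizing invariant}, which means that it turns exact sequences of categories into exact triangles. If we apply it to the perfect complexes on a smooth variety and invert $p$, we get crystalline cohomology made $2$-periodic (\cite{BMS}). This is a good answer for a proper variety. But the result has infinite dimension already for the affine line. For open or singular varieties, the theory that one wants is Berthelot's rigid cohomology.

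Annala, Hoyois and Iwasa showed in \cite{AHI} that the $\mathbf A^1$-colocalization $\TP^\dagger[1/p]$, which is a theory for smooth varieties, is built from rigid cohomology. They observe in their section 6 that it extends formally to a localizing invariant, and point out that no a priori definition of such an invariant is known. There is also a description of the rigid cohomology of affine varieties by cyclic homology (\cite{CCMT}), but it starts from a lifted presentation of the algebra and not from its category of modules.

On the other hand, Efimov and Scholze used the rigidity of the category of localizing motives to define \emph{refined} versions of the cyclic theories (\cite{Efimov}, \cite{MW}). Their definition involves no geometry, and yet overconvergent functions appear in the examples that have been computed. The idea that this construction should be related to rigid cohomology is, to our knowledge, due to them. We show in Theorem \ref{main} below that, for any variety $X$ over $k$, there is a natural isomorphism
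$$
\TPr(X)[1/p] \simeq \bigoplus_{n \in \mathbf Z} R\Gamma_{\rig}(X/K)[2n],
$$
where $K$ is the fraction field of the ring of Witt vectors of $k$. On smooth varieties, the left hand side is also $\TP^\dagger[1/p]$.

The smooth case follows rather quickly from \cite{AHI}. The work lies in the singular case, and we deduce it from a statement that has nothing to do with cyclic homology. If $\U_{\mathrm{loc}}$ denotes the universal localizing invariant that commutes with filtered colimits, then Theorem \ref{perf} says that
$$
\U_{\mathrm{loc}}(X)[1/p] \simeq \U_{\mathrm{loc}}(X_{\perf})[1/p]
$$
for any quasi-compact and quasi-separated $k$-scheme $X$. This was known for algebraic $K$-theory (\cite{KM}, relying on \cite{Weibel}) and for the theories that come from $\mathbf A^1$-invariant motivic spectra (\cite{EK}). In both cases, invariance under nilpotent thickenings is available beforehand. Here it is the point at issue. The usual way to obtain it is to show that the invariant is truncating in the sense of \cite{LT}, and homotopy invariance does not imply this: Efimov gives a counterexample over the base $\mathbf Q[x]$ in \cite{Efimov}.

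Our method is the following. Alterations and transfers reduce the case of a Koszul algebra to that of a divisor with normal crossings. A general ring is resolved by adjoining further variables, as in \cite{Tate}. However, pulling back along an alteration creates closed variables of odd degree. They enter the differentials of the next variables, and no further alteration will simplify them. The main observation is that, in characteristic $p$, adjoining a variable of \emph{even} degree amounts to extracting a $p$-th root, and does not change the motive. The closed odd variables can therefore be killed at no cost, and one may start again.

In section 1, we state the results that we take from the literature. In section 2, we study $p$-th roots and derive homotopy invariance. Section 3 contains the geometric input, namely normal crossings and alterations. It is used in section 4 to treat Koszul algebras.

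Section 5 is devoted to invariance under perfection and its consequences. The comparison with rigid cohomology is proved in section 6.

\section*{Conventions}

Throughout, $k$ is a perfect field of characteristic $p>0$, $W$ is its ring of Witt vectors and $K = W[1/p]$. Schemes are quasi-compact and quasi-separated over $k$, and a \emph{variety} is a separated scheme of finite type. If $A$ is a commutative $k$-algebra, we write $A \to A^{1/p^n}$ for the $n$-th power of Frobenius, seen as a morphism of $k$-algebras, and $A_{\perf}$ for the colimit. We use the same notation for schemes. A \emph{linear category} is a small, idempotent complete, $k$-linear stable $\infty$-category. Algebraic $K$-theory is nonconnective and denoted by $\mathbf K$.

\section{Localizing invariants}

This section contains only known results.

\subsection{Motives}

A localizing invariant is \emph{finitary} if it commutes with filtered colimits. There is a universal one, $\U_{\mathrm{loc}}$, with values in a presentable stable category $\Mot_k$, and it is symmetric monoidal (\cite{BGT}, \cite{Efimov}). We set
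$$
\U(\mathcal C) := \U_{\mathrm{loc}}(\mathcal C)[1/p].
$$
For a scheme or a dg algebra $X$, we write $\U(X) := \U(\Perf(X))$, and $\mathbf 1 := \U(k)$. On dg algebras, $\U$ inverts quasi-isomorphisms and commutes with filtered colimits.

We will use \emph{additivity}: a functor with a finite filtration induces on $\U$ the sum of the maps induced by its graded pieces. In particular, if $\mathcal C$ is linear over a commutative ring $R$, then $\mathbf K_0(R)[1/p]$ acts on $\U(\mathcal C)$, naturally in $\mathcal C$.

We will also use \emph{descent} (\cite{TT}): the presheaf $Y \mapsto \U(\mathcal C \otimes_R \Perf(Y))$ on $R$-schemes sends Zariski and Nisnevich squares to cartesian squares. Its value on a finite union of open subsets is thus the finite limit of its values on their intersections.

\subsection{Refined cyclic homology} \label{refined}

Let $\mathcal D$ be the category of $\THH(k)$-modules in spectra with a circle action. Topological Hochschild homology induces a symmetric monoidal functor $\Mot_k \to \mathcal D$, and $\TC^- = \map_{\mathcal D}(1, \THH(-))$. We have
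$$
\pi_*\TC^-(k) = W[u,t]/(ut-p) \quad \mathrm{and} \quad \TP = \TC^-[1/t],
$$
so that $\TC^-[1/p] = \TP[1/p]$ on linear categories.

Efimov proved that $\Mot_k$ is rigid. The above functor therefore factors through a symmetric monoidal colimit preserving functor
$$
T : \Mot_k \to \mathcal D^{\rig}
$$
to the rigidification of $\mathcal D$. The latter is a full subcategory of $\mathrm{Ind}(\mathcal D)$ whose unit is compact (see \cite{Efimov} and section 1.1 of \cite{MW}). We write
$$
\TPr(\mathcal C)[1/p] := \map(1, T\U_{\mathrm{loc}}(\mathcal C))[1/p].
$$
This is a finitary localizing invariant, and it comes with a natural map to $\TP(\mathcal C)[1/p]$. The map is an isomorphism when $\mathcal C$ is smooth and proper. Indeed, $T\U_{\mathrm{loc}}(\mathcal C)$ is then dualizable, hence compact, hence a constant ind-object.

\subsection{Rigid cohomology} \label{rigid}

Rigid cohomology is the cohomology of the overconvergent site (\cite{LeStum}). This makes $R\Gamma_{\rig}(-/K)$ a presheaf on all varieties, with values in the derived $\infty$-category of $K$. It satisfies descent for \'etale coverings (\cite{CT}) and for proper coverings (\cite{Tsuzuki}). In particular, it is a cdh sheaf and it inverts universal homeomorphisms.

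\subsection{Motivic spectra} \label{spectra}

Let $\mathrm{MS}_k$ be the category of motivic spectra of \cite{AHI}, in which $\mathbf A^1$-invariance is not imposed. It is generated by the compact objects $\Sigma^n_{\mathbf P^1}X_+$, with $X$ a smooth variety and $n \in \mathbf Z$. The $\mathbf A^1$-invariant spectra are stable under limits and colimits and form the category of Morel and Voevodsky.

A localizing invariant $E$ with values in spectra defines, functorially, a $\mathrm{KGL}$-module in $\mathrm{MS}_k$. All its levels are equal to $E$ and the bonding maps are given by the Bott class. The crystalline spectrum $\mathbf H$ has levels $R\Gamma_{\mathrm{crys}}(-/W)[2n]$ and its bonding maps are given by $c_1(\mathcal O(1))$. We need the following results of \cite{AHI}.

\begin{enumerate}
\item If $X$ is smooth and projective, then $X_+$ is dualizable.
\item The rational motivic cohomology spectrum $\HQ$ is $\mathbf A^1$-invariant and idempotent. Its modules form a full subcategory of $\mathrm{MS}_k$, made of the rational spectra that are $\mathrm{MGL}$-modules up to homotopy.
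\item If $\mathbf M$ is $\TP$ or $\mathbf H$, there is an orientable $\mathbf A^1$-invariant spectrum $\mathbf M^\dagger$ with a map $\mathbf M^\dagger \to \mathbf M$ that induces an isomorphism on $\Sigma^n_{\mathbf P^1}X_+$ whenever $X$ is smooth and projective.
\item The spectrum $\mathbf H^\dagger[1/p]$ represents rigid cohomology on smooth varieties (Proposition 6.27 of \cite{AHI}).
\end{enumerate}

Finally, as a consequence of de Jong's theorem, an $\mathbf A^1$-invariant $\HQ$-module is zero if it vanishes on all $\Sigma^n_{\mathbf P^1}X_+$ with $X$ smooth and projective (\cite{CD}, sections 4.4 and 15.2).

\section{Roots}

It will be convenient to treat all variables of even degree as if they had degree zero.

\begin{dfn}
A \emph{dg ring} is a $\mathbf Z/2$-graded differential $k$-algebra $B$ such that $ab = (-1)^{|a||b|}ba$, and $a^2 = 0$ when $a$ is odd. We denote by $\V(B)$ the value of $\U$ on the corresponding $2$-periodic dg algebra.
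\end{dfn}

A commutative $k$-algebra $A$ is a dg ring with no odd part. The corresponding dg algebra is $A[\beta^{\pm 1}]$ with $\beta$ of degree $2$, so that $\V(A) = \U(A) \otimes \V(k)$.

If $z$ is a homogeneous cycle in a dg ring $B$, we write $B\langle x \mid z\rangle$ for the dg ring obtained by \emph{adjoining a variable} $x$ with $dx = z$. The variable is exterior if it is odd and polynomial if it is even. We never use divided powers.

\begin{lem} \label{root}
Let $B$ be a dg ring, $a \in B$ an even cycle, $z \in B$ an odd cycle and $B' := B[y]/(y^p-a)$ with $dy = z$. Then $\V(B) \simeq \V(B')$. The same holds for $\U$ when $B$ is an ordinary ring.
\end{lem}

\pf
The $B$-submodules $B + By + \cdots + By^i$, for $0 \leq i < p$, are stable under $d$. They form a filtration of $B'$ with $p$ graded pieces isomorphic to $B$. In particular, restriction of scalars preserves perfect modules.

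The element $\delta := y \otimes 1 - 1 \otimes y$ is a cycle, and $B' \otimes_B B' = B'[\delta]/\delta^p$. The powers of $\delta$ define a filtration of this bimodule with $p$ graded pieces isomorphic to the diagonal bimodule $B'$.

Thus, both composites of extension and restriction of scalars have a filtration with $p$ graded pieces equal to the identity. By additivity, they induce multiplication by $p$, which is invertible. $\Box$

\begin{cor} \label{frob}
If $R$ is a smooth $k$-algebra, then $\U(R) \simeq \U(R_{\perf})$. If $B$ is a dg ring over $R$, then $\V(B) \simeq \V(B \otimes_R R^{1/p})$.
\end{cor}

\pf
By descent, we may assume that $R$ has \'etale coordinates. Then $R^{1/p}$ is obtained by adjoining their $p$-th roots and the lemma applies. For the first assertion, we iterate and take the colimit. $\Box$

\medskip
For $K$-theory, the next result is due to Weibel and Tabuada (\cite{Weibel}, \cite{Tabuada}), and the proof is a form of their argument.

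\begin{prop} \label{homot}
We have $\mathbf 1 \simeq \U(k[x])$.
\end{prop}

\pf
Let $\mathcal T \subset \Perf(k[s])$ be the subcategory of complexes supported at $s=0$. It is generated by the module $k$, whose only self-extension of nonzero degree is, up to a scalar, the class of $k[s]/s^2$. Let $\varphi_* : \mathcal T \to \mathcal T$ be restriction of scalars along $s \mapsto s^p$. The proof of Lemma \ref{root} shows that $\U(\varphi_*)$ is invertible. On the other hand, $\varphi_*k = k$ and $\varphi_*$ splits the extension $k[s]/s^2$. The colimit of $\mathcal T$ along $\varphi_*$ is therefore $\Perf(k)$. It follows that the object $k$ induces an isomorphism $\mathbf 1 \simeq \U(\mathcal T)$.

Localization on the projective line now gives an exact triangle
$$
\mathbf 1 \stackrel{[\mathcal O_\infty]}{\longrightarrow} \U(\mathbf P^1) \longrightarrow \U(\mathbf A^1).
$$
The motive $\U(\mathbf P^1)$ is free on $[\mathcal O]$ and $[\mathcal O(-1)]$. It is therefore also free on $[\mathcal O]$ and $[\mathcal O_\infty]$, and the assertion follows. $\Box$

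\begin{cor} \label{graded}
If a dg algebra $A = \oplus_{n \geq 0} A_n$ has an extra grading that is preserved by $d$, then $\U(A_0) \simeq \U(A)$. The same holds for $\V$ and dg rings.
\end{cor}

\pf
Evaluations at $x=0$ and $x=1$ induce the same map $\U(A[x]) \to \U(A)$, because both are inverse to the isomorphism $\U(A) \simeq \U(A[x])$. We compose them with the morphism $A \to A[x]$ that multiplies $A_n$ by $x^n$. This shows that the projector onto $A_0$ induces the identity of $\U(A)$. $\Box$

\begin{cor} \label{even}
If $y$ is an even variable, then $\V(B) \simeq \V(B\langle y \mid z\rangle)$ for any odd cycle $z$.
\end{cor}

\pf
The element $w := y^p$ is a cycle. We apply Corollary \ref{graded} to $B \to B[w]$ and Lemma \ref{root} to $B[w] \to B[w][y]/(y^p-w) = B\langle y \mid z\rangle$. $\Box$

\medskip
We will get back from $\V$ to $\U$ with the following.

\begin{lem} \label{period}
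We have $\V(k) \simeq \mathbf 1 \oplus \mathbf 1[1]$.
\end{lem}

\pf
The kernel of the localization $\Perf(k[\beta]) \to \Perf(k[\beta^{\pm 1}])$ is generated by the cone of $\beta$, whose endomorphism algebra is exterior on one generator. By Corollary \ref{graded}, both this kernel and $k[\beta]$ have motive $\mathbf 1$. The map between them is the class of the cone of $\beta$, which is zero since $\beta$ has even degree. $\Box$

\section{Normal crossings}

For a scheme $X$, we set
$$
N(X) := \fib(\U(X) \to \U(X_{\perf})).
$$
Our aim is to show that $N = 0$. Since perfection commutes with \'etale base change, $N$ satisfies Nisnevich descent. It vanishes on smooth varieties by Corollary \ref{frob}.

\begin{prop} \label{monom}
Let $(t_1, \ldots, t_r) : P \to \mathbf A^r$ be a smooth morphism of varieties and $D \subset P$ the subscheme $t_1^{m_1}\cdots t_r^{m_r} = 0$, with all $m_i \geq 1$. Then $N(D) = 0$.
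\end{prop}

The \'etale neighborhoods in the proof are those of the purity theorem of \cite{MV}.

\medskip
\pf
We use induction on $r$, the scheme $D$ being empty for $r=0$. Let $Z$ be the smooth subvariety $t_1 = \cdots = t_r = 0$. On any open subset where some $t_i$ is invertible, $D$ is defined by a monomial in the other functions. Induction and descent give $N(D \setminus Z) = 0$.

By descent again, we may assume that $P$ is affine and that there is an \'etale map $(s,t) : P \to \mathbf A^e \times \mathbf A^r$. Then $Z$ is \'etale over $\mathbf A^e$, and $P' := Z \times \mathbf A^r$ is \'etale over $\mathbf A^e \times \mathbf A^r$. The locus $t=0$ in $P \times_{\mathbf A^{e+r}} P'$ is $Z \times_{\mathbf A^e} Z$, in which the diagonal is open and closed. We remove the rest of this locus and call $P''$ what is left. Both projections
$$
P \longleftarrow P'' \longrightarrow P'
$$
are \'etale, compatible with $t$, and isomorphisms over $Z$.

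Let $D'$ and $D''$ be defined by the same monomial in $P'$ and $P''$. The first paragraph also shows that $N(D' \setminus Z) = N(D'' \setminus Z) = 0$. Nisnevich descent therefore gives
$$
N(D) \simeq N(D'') \simeq N(D').
$$
The ring of $D'$ is graded by the degree in $t$, with the ring of $Z$ in degree zero. Applying Corollary \ref{graded} to all the $D'^{1/p^n}$, we get $N(D') \simeq N(Z) = 0$. $\Box$

\begin{lem} \label{alter}
Let $R$ be a smooth $k$-algebra which is a domain, and $f_1, \ldots, f_c \in R$. There exists a smooth variety $P$, projective over $\Spec R$, with the following properties.
\begin{enumerate}
\item Locally on $P$, either all the $f_i$ are zero, or one of them divides the others and is, up to a unit, a monomial as in Proposition \ref{monom}.
\item For any $R$-linear category $\mathcal C$, the map $\U(\mathcal C) \to \U(\mathcal C \otimes_R \Perf(P))$ has a retraction, natural in $\mathcal C$.
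\end{enumerate}
\end{lem}

\pf
If all the $f_i$ are zero, we take $P = \Spec R$. Otherwise, we blow up the ideal that they generate. Gabber's theorem (\cite{IT}, Theorem 2.1) provides, for each prime $\ell \neq p$, a projective alteration of this blowing up, of degree prime to $\ell$, whose source is smooth and on which the inverse image of the exceptional divisor is supported on a strict normal crossings divisor.

We choose one such alteration, and one more for each prime $\ell \neq p$ that divides its degree. This gives finitely many maps $\pi_j : P_j \to \Spec R$, of generic degrees $d_j$, and integers $n_j$ such that $\sum n_jd_j$ is a power of $p$. The disjoint union $P$ of the $P_j$ has the first property.

Since $R$ is regular, $R\pi_{j*}$ is an $R$-linear functor $\Perf(P_j) \to \Perf(R)$. By the projection formula, the endomorphism $\sum n_j R\pi_{j*}\pi_j^*$ of $\U(\mathcal C)$ is the action of
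$$
\alpha := \sum n_j [R\pi_{j*}\mathcal O_{P_j}] \in \mathbf K_0(R).
$$
The rank of $\alpha$ is a power of $p$, and classes of rank zero are nilpotent. Hence $\alpha$ is a unit of $\mathbf K_0(R)[1/p]$, and $\alpha^{-1}\sum n_j R\pi_{j*}$ is the retraction. $\Box$

\section{Koszul algebras}

If $B$ is a dg ring, we let $B^\flat$ be the perfection of the ordinary ring
$$
\overline B := B^{\mathrm{ev}}/(dB^{\mathrm{odd}} + B^{\mathrm{odd}} \cdot B^{\mathrm{odd}}).
$$
There is a natural morphism of dg rings $B \to B^\flat$, and we set
$$
M(B) := \fib(\V(B) \to \V(B^\flat)).
$$
The functor $M$ commutes with filtered colimits and with finite products. For an ordinary ring $A$, we have $M(A) = N(\Spec A) \otimes \V(k)$.

\begin{lem} \label{flat}
We have $H^{\mathrm{ev}}(B)_{\perf} \simeq B^\flat$. In particular, $M$ inverts quasi-isomorphisms.
\end{lem}

\pf
The $p$-th power of an even element is a cycle, so the image of $H^{\mathrm{ev}}(B) \to \overline B$ contains all $p$-th powers. A cycle that maps to zero has the form $z = da + \nu$, where $\nu$ is a sum of products of two odd elements. Then $\nu^p = 0$, and $z^p = d(a(da)^{p-1})$ is a boundary. $\Box$

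\begin{dfn}
A \emph{Koszul algebra} is a dg ring
$$
\Kos(R; f_1, \ldots, f_c) := R\langle \xi_1 \mid f_1\rangle \cdots \langle \xi_c \mid f_c\rangle,
$$
where $R$ is a filtered colimit of smooth $k$-algebras, the $f_i$ belong to $R$ and the $\xi_i$ are odd.
\end{dfn}

\begin{prop} \label{koszul}
If $S$ is a Koszul algebra, then $M(S) = 0$.
\end{prop}

\pf
We write $S = \Kos(R;f)$, and we may assume that $R$ is a smooth domain.

Suppose first that $f$ has one of the two shapes in Lemma \ref{alter}. If all the $f_i$ are zero, then $S$ is an exterior algebra over $R$. If, say, $f_i = a_if_1$ for $i>1$, we replace $\xi_i$ by the cycle $\xi_i - a_i\xi_1$. Since $f_1$ is not a zero divisor, we see that $S$ is quasi-isomorphic to an exterior algebra over $R/f_1$. In both cases, $M(S) = 0$ by Corollary \ref{graded} together with Corollary \ref{frob} or Proposition \ref{monom}. Note that $f^p$ has the same shape as $f$.

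In general, consider the morphism
$$
\rho : \Kos(R;f^p) \to \Kos(R;f), \qquad \xi_i \mapsto f_i^{p-1}\xi_i.
$$
We claim that $\V(\rho)$ is an isomorphism. By Lemma \ref{alter}, it is a retract of the same map after extension of scalars to $P$. By descent on $P$, we are reduced to the special case above. There, $M$ vanishes on both sides and $\rho^\flat$ is an isomorphism. This proves the claim.

Corollary \ref{frob} and the claim now show that both maps
$$
\Kos(R;f) \to \Kos(R^{1/p};f) \to \Kos(R^{1/p};f^{1/p})
$$
are inverted by $\V$. Hence $\V(S) \simeq \V(S_\infty)$ with $S_\infty := \varinjlim \Kos(R^{1/p^n};f^{1/p^n})$. If $J_i \subset R_{\perf}$ denotes the ideal generated by all the $f_i^{1/p^n}$, then $S_\infty$ is the tensor product over $R_{\perf}$ of the flat resolutions $[J_i \to R_{\perf}]$ of the perfect rings $R_{\perf}/J_i$. Perfect algebras over a perfect ring are Tor-independent (\cite{BS}, Lemma 3.16). It follows that
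$$
S_\infty \to R_{\perf}/(J_1 + \cdots + J_c) = S^\flat
$$
is a quasi-isomorphism. $\Box$

\begin{cor} \label{split}
For any dg ring $B$, the map $M(B) \to \V(B)$ has a retraction.
\end{cor}

\pf
Let $R$ be the polynomial ring on the set of even cycles of $B$. We choose generators $f_i$ of the kernel of $R \to H^{\mathrm{ev}}(B)$, and odd elements of $B$ whose differentials are the images of the $f_i$. They define a morphism $S \to B$, where $S = \Kos(R;f)$ may have infinitely many odd variables but is a filtered colimit of Koszul algebras. By Lemma \ref{flat}, we have $S^\flat \simeq B^\flat$. The composite $\V(S) \to \V(B) \to \V(B^\flat)$ is therefore an isomorphism, and the triangle that defines $M(B)$ splits. $\Box$

\section{Perfection}

We start with two elementary lemmas on the adjunction of variables.

\begin{lem} \label{transport}
Let $u : B \to B'$ be a quasi-isomorphism of dg rings. If $C'$ is obtained from $B'$ by adjoining $n$ variables, then $u$ extends to a quasi-isomorphism $C \to C'$, where $C$ is obtained from $B$ by adjoining $n$ variables.
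\end{lem}

\pf
It is enough to treat $C' = B'\langle x' \mid z'\rangle$. There exist a cycle $z \in B$ and an element $w \in B'$ with $u(z) = z' + dw$. We set $C := B\langle x \mid z\rangle$ and send $x$ to $x' + w$. This map respects the increasing filtrations by the degree in $x$ and $x'$, and it induces $u$ on each nonzero graded piece. $\Box$

\medskip
We denote by $\Lambda := k\langle \epsilon \mid 0\rangle$ the exterior algebra on one closed odd variable.

\begin{lem} \label{kill}
There exists a dg ring $L$, obtained from $\Lambda$ by adjoining a sequence of even variables, with a quasi-isomorphism $k[z_0, z_1, \ldots] \to L$.
\end{lem}

\pf
We set $L_0 := \Lambda$, $\epsilon_0 := \epsilon$ and
$$
L_{n+1} := L_n\langle y_n \mid \epsilon_n\rangle, \qquad z_n := y_n^p, \qquad \epsilon_{n+1} := y_n^{p-1}\epsilon_n.
$$
The formula $d(y_0^m) = my_0^{m-1}\epsilon_0$ shows that $k[z_0]\langle \epsilon_1 \mid 0\rangle \to L_1$ is a quasi-isomorphism. Using the proof of the previous lemma with $w = 0$, we see by induction that the same is true of
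$$
k[z_0, \ldots, z_{n-1}]\langle \epsilon_n \mid 0\rangle \to L_n.
$$
Since $\epsilon_n$ is a boundary in $L_{n+1}$, we may take $L := \varinjlim L_n$. $\Box$

\begin{thm} \label{perf}
For any dg ring $B$, we have $\V(B) \simeq \V(B^\flat)$. For any scheme $X$, we have
$$
\U(X) \simeq \U(X_{\perf}).
$$
\end{thm}

\pf
We build a quasi-isomorphism $\widetilde B \to B$ by Tate's process. Starting from $k$, we adjoin a closed variable for each homogeneous cohomology class of $B$. Then we adjoin variables that kill all the homogeneous cycles whose image in $B$ is a boundary, and we repeat this last step countably many times. The differential of each variable involves only finitely many variables of the earlier steps. Thus $\widetilde B$ is a filtered union of dg rings obtained from $k$ by adjoining finitely many variables. Proposition \ref{cells} below gives $M(B) = M(\widetilde B) = 0$.

In particular, $N(\Spec A) \otimes \V(k) = 0$ for any commutative $k$-algebra $A$. Lemma \ref{period} implies that $N(\Spec A) = 0$, and the second assertion follows by descent. $\Box$

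\begin{prop} \label{cells}
If $B$ is obtained from a Koszul algebra $S$ by adjoining $n$ variables, then $M(B) = 0$.
\end{prop}

\pf
We use induction on $n$, for all Koszul algebras at once. The case $n=0$ is Proposition \ref{koszul}. Let $n \geq 1$ and $S = \Kos(R;f)$. Since $B$ is defined by finitely many elements of $R$, we may assume that $R$ is a smooth domain.

\smallskip
\emph{We first reduce to the case where $f$ has one of the two shapes in Lemma \ref{alter}.} Let $P$ be as in that lemma. We cover it by finitely many connected affine open subsets on which $f$ has one of these shapes, and denote by $\Spec R_I$ their nonempty intersections. As a dg module over $R$, $B$ is an increasing union of iterated extensions of free modules. Hence $B \otimes_R R_I$ is the derived tensor product. It is obtained from $\Kos(R_I;f)$ by adjoining $n$ variables. By Corollary \ref{split}, Lemma \ref{alter} and descent, the composite
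$$
M(B) \to \V(B) \to \varprojlim_I \V(B \otimes_R R_I)
$$
has a retraction. It also factors through $\varprojlim_I M(B \otimes_R R_I)$. It is therefore sufficient to show that each $M(B \otimes_R R_I)$ is zero.

\smallskip
\emph{We now remove the closed odd variables.} After the change of variables made in Proposition \ref{koszul}, we have
$$
S = S_0 \otimes_k \Lambda^{\otimes s},
$$
where $S_0$ is either $R$, or $\Kos(R;g)$ with $g$ a single element that is not a zero divisor. With $L$ as in Lemma \ref{kill}, we set
$$
B' := B \otimes_{\Lambda^{\otimes s}} L^{\otimes s}.
$$
This dg ring is obtained from $B$ by adjoining a sequence of even variables, so that $\V(B) \simeq \V(B')$ by Corollary \ref{even}. The map $M(B) \to \V(B')$ thus has a retraction, and it factors through $M(B')$. It is therefore sufficient to show that $M(B') = 0$.

\smallskip
\emph{Finally, we absorb one variable.} We may also see $B'$ as obtained from $S_0 \otimes L^{\otimes s}$ by adjoining $n$ variables. Lemma \ref{kill} gives a quasi-isomorphism $S_0[\underline z] \to S_0 \otimes L^{\otimes s}$, where $\underline z$ is a family of closed even variables. By Lemma \ref{transport}, $B'$ is quasi-isomorphic to a dg ring $B''$ obtained from $S_0[\underline z]$ by adjoining $n$ variables. Let $x$ be the first of them.

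The even part of $S_0[\underline z]$ is $R[\underline z]$, and there is no nonzero odd cycle because $g$ is not a zero divisor. If $x$ is odd, then $dx \in R[\underline z]$, and adjoining $x$ gives a Koszul algebra over $R[\underline z]$. If $x$ is even, then $dx = 0$, and adjoining $x$ gives a Koszul algebra over $R[\underline z, x]$. In both cases, $B''$ is obtained from a Koszul algebra by adjoining $n-1$ variables. Hence $M(B') = M(B'') = 0$. $\Box$

\begin{cor} \label{cdh}
Let $E$ be a finitary localizing invariant of $k$-linear categories, with values in a presentable stable category. Then $E[1/p]$ inverts universal homeomorphisms of schemes, and satisfies cdh descent and Milnor excision.
\end{cor}

\pf
The functor $E[1/p]$ factors through $\U$, so that $E(X)[1/p] \simeq E(X_{\perf})[1/p]$. A universal homeomorphism induces an isomorphism on perfections (\cite{BS}, Lemma 3.8). Moreover, Antieau, Mathew and Morrow prove in section 4 of \cite{AMM} that, for any localizing invariant $E$, the presheaf $X \mapsto E(X_{\perf})$ is a cdh sheaf that satisfies excision. $\Box$

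\medskip
Taking $k = \mathbf F_p$, we see that this applies on $\mathbf F_p$-schemes to any finitary localizing invariant of stable categories. It also applies to
$$
X \mapsto \mathbf K(\Perf(X) \otimes_k \mathcal C)[1/p]
$$
for an arbitrary linear category $\mathcal C$, with no connectivity assumption.

\begin{cor} \label{dual}
If $X$ is a variety, then $\U(X)$ belongs to the thick subcategory generated by the motives of smooth projective varieties. In particular, it is dualizable over $\mathbf 1$.
\end{cor}

\pf
For smooth $X$, this is a theorem of Tabuada and Van den Bergh on finitary homotopy invariant localizing invariants with $\mathbf Z[1/p]$-linear values (\cite{TV}, section 2). It applies to $\U$ by Proposition \ref{homot}.

In general, we may assume that $X = \Spec R/(f)$ with $R$ a polynomial ring. Let $S$ be the usual $\mathbf Z$-graded Koszul complex of $f$, let $P$ be as in Lemma \ref{alter}, and let $D \subset P$ be the reduced inverse image of $X$. Theorem \ref{perf} and Lemma \ref{period} give $\U(S) \simeq \U(X)$. Applied on the affine open subsets of $P$, they also give
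$$
\U(\Perf(S) \otimes_R \Perf(P)) \simeq \U(D).
$$
Hence $\U(X)$ is a retract of $\U(D)$. Now $D$ is either $P$ or a strict normal crossings divisor. By cdh descent, $\U(D)$ is a finite limit of motives of smooth varieties. $\Box$

\section{Rigid cohomology}

\begin{thm} \label{main}
For any variety $X$ over $k$, there is a $K$-linear isomorphism
$$
\TPr(X)[1/p] \simeq \bigoplus_{n \in \mathbf Z} R\Gamma_{\rig}(X/K)[2n],
$$
natural in $X$. Moreover, the motivic spectrum attached to $\TPr[1/p]$ is $\TP^\dagger[1/p]$.
\end{thm}

\pf
Both sides are cdh sheaves that invert universal homeomorphisms, by Corollary \ref{cdh} and section \ref{rigid}. It is therefore sufficient to prove Lemma \ref{extend} and Proposition \ref{smooth} below. $\Box$

\begin{lem} \label{extend}
A cdh sheaf $F$ of complexes of $K$-vector spaces on varieties that inverts universal homeomorphisms can be recovered, functorially, from its restriction to smooth varieties.
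\end{lem}

\pf
Let $G$ be the cdh sheaf associated to the left Kan extension of this restriction, and set
$$
G'(X) := \varinjlim_n G(X^{1/p^n}).
$$
This is again a cdh sheaf, and it depends only on the restriction of $F$. Since $F$ inverts Frobenius, the counit $G \to F$ extends to a map $G' \to F$. We show that it is an isomorphism.

We evaluate presheaves on arbitrary $k$-algebras by filtered colimits. Isomorphisms of cdh sheaves are detected on henselian valuation rings $V$ (\cite{EHIK}, section 2). On such a ring, our map is $G(V_{\perf}) \to F(V_{\perf})$. Since $V_{\perf}$ is a henselian valuation ring too, $G(V_{\perf})$ is the value of the Kan extension before sheafification. Finally, a perfect valuation ring over $k$ is a filtered colimit of smooth $k$-algebras, by Temkin's inseparable local uniformization (\cite{AD}, section 4). On such an algebra, the Kan extension agrees with $F$. $\Box$

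\begin{prop} \label{smooth}
If $\mathbf E$ denotes the motivic spectrum attached to $\TPr[1/p]$, then
$$
\mathbf E \simeq \TP^\dagger[1/p] \simeq \bigoplus_{n \in \mathbf Z} \Sigma^n_{\mathbf P^1}\mathbf H^\dagger[1/p].
$$
\end{prop}

\pf
These three spectra are $\HQ$-modules, and they are $\mathbf A^1$-invariant (use Proposition \ref{homot} for the first one). Each of them has a map to $\TP[1/p]$ that induces an isomorphism on $\Sigma^n_{\mathbf P^1}X_+$ when $X$ is smooth and projective. This follows from sections \ref{refined} and \ref{spectra}, together with Lemma \ref{adams} below for the third one. We show that any two spectra $\mathbf E_1, \mathbf E_2$ with these properties are isomorphic.

If $X$ is smooth and projective, then $X_+$ is dualizable. The spectrum $\HQ \otimes \Sigma^n_{\mathbf P^1}X_+$ is thus an internal Hom with values in $\HQ$, and it is $\mathbf A^1$-invariant. By the last assertion of section \ref{spectra}, these objects generate the $\mathbf A^1$-invariant $\HQ$-modules under shifts and colimits. The cofibre $\mathbf F$ of $\mathbf E_2 \to \TP[1/p]$ is an $\HQ$-module that is right orthogonal to all of them. Therefore
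$$
\map(\mathbf E_1, \mathbf F) = 0.
$$
The same holds for $K$-linear maps, as the bar resolution of $\mathbf E_1$ shows. Hence $\mathbf E_1 \to \TP[1/p]$ lifts uniquely to a map $\mathbf E_1 \to \mathbf E_2$. This lift is an isomorphism because it induces one on the generators. $\Box$

\medskip
The last lemma is the known rational splitting of the filtration of \cite{BMS}. We include the proof because we need it to be compatible with the bonding maps.

\begin{lem} \label{adams}
There is an isomorphism of motivic spectra $\TP[1/p] \simeq \bigoplus_{n \in \mathbf Z} \Sigma^n_{\mathbf P^1}\mathbf H[1/p]$.
\end{lem}

\pf
We consider $F := \TP[1/p]$ and $H := R\Gamma_{\mathrm{crys}}(-/W)[1/p]$ as presheaves of $E_\infty$-rings on smooth varieties. By Theorems 1.10 and 1.12 of \cite{BMS}, $F$ has a multiplicative filtration with graded ring $H[t^{\pm 1}]$, where $\mathrm{gr}^nF = Ht^{-n} = H[2n]$. It is finite on each homotopy group because $H(X)$ is bounded. By section 9.4 of \cite{BMS}, the Adams operation attached to $1+p \in \mathbf Z_p^\times$ is an automorphism of this filtered ring that acts on $\mathrm{gr}^nF$ by $(1+p)^n$.

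It follows that $F$ is the direct sum of its generalized eigenspaces $F_n$ for the eigenvalues $(1+p)^n$. This decomposition is functorial, and it is a grading of $E_\infty$-rings since eigenvalues multiply in a tensor product. The maps
$$
F_n \longleftarrow (\mathrm{Fil}^nF)_n \longrightarrow \mathrm{gr}^nF
$$
are multiplicative isomorphisms, so that $F \simeq H[t^{\pm 1}]$.

The Bott class is a nonzero element of the reduced part of $\pi_0F(\mathbf P^1)$, which is the line spanned by $c_1(\mathcal O(1))t^{-1}$. After multiplying $t$ by an element of $K^\times$, we may assume that these two classes are equal. The isomorphism then identifies the bonding maps. $\Box$

\medskip
We may finally check that no information was lost when we replaced an object of $\mathcal D^{\rig}$ by its underlying spectrum.

\begin{cor}
If $X$ is a variety over $k$, then $T\U(X)$ belongs to the thick subcategory of $\mathcal D^{\rig}$ generated by $1[1/p]$, and we have for all $i \in \mathbf Z$,
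$$
\pi_i\TPr(X)[1/p] \simeq \bigoplus_{j \equiv i \bmod 2} H^j_{\rig}(X/K).
$$
\end{cor}

\pf
By Corollary \ref{dual}, it is enough to prove the first assertion when $X$ is smooth and projective. Then $T\U_{\mathrm{loc}}(X)$ is the constant ind-object $\THH(X)$, which belongs to the thick subcategory of $\mathcal D$ generated by the unit (\cite{AMN}). The second assertion follows from Theorem \ref{main}. $\Box$

\end{document}
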